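\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\SG}{{\mathcal G}}
\newcommand{\ST}{{\mathcal T}}
\newcommand{\SO}{{\mathcal O}}
\newcommand{\SW}{{\mathcal W}}
\newcommand{\diff}{\operatorname{Diff}}

\begin{document}

\title{The $C^1$ Palis Conjecture in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Palis conjectured that every diffeomorphism can be approximated by one which is hyperbolic, has a homoclinic tangency, or has a heterodimensional cycle. In the $C^1$ topology this is known on surfaces and for volume preserving diffeomorphisms. We prove it for all diffeomorphisms of closed three-manifolds. In any dimension, we show that generic diffeomorphisms far from these two bifurcations have no aperiodic classes, and we prove the conjecture for partially hyperbolic systems with one-dimensional center.
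\end{abstract}

\maketitle

\section{Introduction and Statement of the Results}

Let $M$ be a closed smooth manifold of dimension $d$, and let $\diff^1(M)$ be its group of diffeomorphisms with the $C^1$ topology. A diffeomorphism is \emph{hyperbolic} if its chain recurrent set is a hyperbolic set or, equivalently, if it satisfies Axiom A and has no cycles.

Hyperbolic diffeomorphisms are not dense when $d\geq 3$, and one would like to know what stands in the way. The work of Ma\~n\'e \cite{M} and Hayashi \cite{H1} on stability gives a first answer: a diffeomorphism which is not hyperbolic can be perturbed to have a non-hyperbolic periodic orbit. Such an orbit is a local accident, which another perturbation removes. Palis \cite{Pa} conjectured that the real obstructions are two global bifurcations. A \emph{homoclinic tangency} is a non-transverse intersection between the stable and unstable manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} consists of two hyperbolic periodic orbits with different stable dimensions, such that the unstable manifold of each meets the stable manifold of the other. The conjecture says that the diffeomorphisms which are hyperbolic or display one of these bifurcations are dense.

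Pujals and Sambarino \cite{PS1} proved the $C^1$ conjecture on surfaces. It also holds among volume preserving diffeomorphisms. Arbieto and Catalan \cite{AC} prove the conservative version of the theorem of Ma\~n\'e and Hayashi, and deduce the conjecture by an argument of Crovisier. That deduction rests on the transitivity of generic conservative diffeomorphisms \cite{BC1}, which allows one to connect any two saddles. Without an invariant volume, the saddles produced by a perturbation may lie in different chain recurrence classes, and no cycle need exist between them.

For general diffeomorphisms in dimension $d\geq3$ there has been a long series of partial results. Bonatti, Gan and Wen \cite{BGW} and Crovisier \cite{C2} proved the weak form of the conjecture, which opposes Morse--Smale systems to horseshoes. Wen \cite{W}, Crovisier \cite{C3} and Crovisier, Sambarino and Yang \cite{CSY} obtained partial hyperbolicity far from homoclinic bifurcations. Crovisier and Pujals \cite{CP} showed that, generically and far from these bifurcations, finitely many hyperbolic attractors attract an open and dense set of points. Their theorem leaves aside the classes of saddle type, that is, the homoclinic classes which are neither attractors nor repellers, and the \emph{aperiodic classes}, which contain no periodic point. To our knowledge the conjecture has remained open in every dimension $d\geq 3$. Our main result is the following.

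\begin{theorem}\label{t.main}
If $d=3$, every $f\in\diff^1(M)$ can be $C^1$-approximated by a diffeomorphism which is hyperbolic, has a homoclinic tangency, or has a heterodimensional cycle.
\end{theorem}

Most of the proof works in any dimension. We say that $f$ is \emph{far from homoclinic bifurcations} if it has a neighborhood in which no diffeomorphism has a homoclinic tangency or a heterodimensional cycle. A one-dimensional bundle in a dominated splitting over a homoclinic class is \emph{weak} if the class has periodic orbits whose Lyapunov exponents along it are arbitrarily close to zero.

\begin{theorem}\label{t.general}
Let $d$ be arbitrary, and let $f$ be generic among the diffeomorphisms far from homoclinic bifurcations. Then $f$ has no aperiodic class. Moreover, every homoclinic class of $f$ is hyperbolic, unless it has a dominated splitting $E^s\oplus E^c_1\oplus E^c_2\oplus E^u$ into four non-trivial bundles in which both $E^c_1$ and $E^c_2$ are weak.
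\end{theorem}

We do not exclude the exceptional classes of Theorem \ref{t.general}, so for $d\geq4$ the conjecture is reduced to them but not settled. A compact invariant set is \emph{partially hyperbolic with one-dimensional center} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded and $\dim E^c=1$.

\begin{corollary}\label{c.ph}
In any dimension, a diffeomorphism whose chain recurrent set is partially hyperbolic with one-dimensional center can be $C^1$-approximated by one which is hyperbolic or has a heterodimensional cycle.
\end{corollary}

We start from a dichotomy taken from \cite{CP} and \cite{BC2}. Either the class lies in a submanifold, where the theory of Pujals and Sambarino makes it hyperbolic, or it contains two points on the same strong stable leaf. In the second case a cycle appears if both points can be turned into homoclinic points while staying on one leaf. The connecting lemma handles either point, but the perturbation may destroy the orbit that leads to the other.

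To get around this we look at the two points after they have come very close, and we select a closest pair, in the spirit of Pugh's closing lemma \cite{Pu}. This leaves an empty tube between them. Any unstable manifold that reaches the entrance of the tube can be swept across the strong stable leaf. In a homoclinic class, the point whose neighborhood is visited first needs no perturbation, so one application of the connecting lemma is enough. Near an aperiodic class we reach the entrance by an orbit built backwards, one step at a time.

In section 2 we recall the perturbation tools and a criterion for the creation of cycles. In section 3 we study closest pairs and construct the tube. Sections 4 and 5 treat homoclinic and aperiodic classes, and section 6 completes the proofs. The appendix deals with the first case of the dichotomy.

\section{Perturbation Lemmas}

In this section and the next, $f$ is any $C^1$ diffeomorphism and $\Lambda$ is a partially hyperbolic set with one-dimensional center. By \cite{G1} there are a continuous Riemannian metric making the three bundles orthogonal and constants $0<\lambda<1<A$ such that, on $\Lambda$, we have $\|Df^{\pm1}\|< A$ and
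\begin{equation}\label{e.metric}
\|Df|E^s\|\leq\lambda\min\{1,\|Df|E^c\|\},\quad
\|Df^{-1}|E^u\|\leq\lambda\min\{1,\|Df^{-1}|E^c\|\}.
\end{equation}
Lengths and balls refer to this metric. The $C^1$ distance and the exponential map refer to a fixed smooth one. For nearby points we write $z-x=\exp_x^{-1}(z)$ and $x+v=\exp_x(v)$, and we decompose $v=v^s+v^c+v^u$. At a small scale, vectors based at nearby points can be added, and $f$ can be replaced by its derivative, with errors which are uniformly negligible compared with the scale.

The number $\eps>0$ will be small. We write $O(\eps)$ for a quantity bounded by $C\eps$, where $C$ depends only on $f$, $\lambda$, $A$ and the conformal class of the metric.

All the orbits of perturbations considered below stay as close to $\Lambda$ as we wish, and we do not repeat this. Along such orbits, a diffeomorphism $g$ which is $O(\eps)$-close to $f$ has a splitting of the same kind. Its local strong manifolds $W^{ss}$ and $W^{uu}$ have uniform size, make an angle $O(\eps)$ with $E^s$ and $E^u$, and depend continuously on the point and on $g$. For a periodic point $p$, we denote by $\lambda^c(p)$ its center Lyapunov exponent, and by $W^s(p)$ and $W^u(p)$ the invariant manifolds of its orbit $\SO(p)$. Homoclinic and heteroclinic orbits between periodic points with $\lambda^c<0$ are automatically transverse.

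A \emph{strong stable connection} in a set $X\subset\Lambda$ is a pair of distinct points of $X$ on the same leaf $W^{ss}$.

Our first tool is elementary. If $r$ is small and $v\in T_xM$ satisfies $|v|=O(\eps)r$, there is a diffeomorphism supported in $B(x,r)$ and $O(\eps)$-close to the identity which sends $x+w$ to $x+w+v$ whenever $|w|\leq r/2$. It can be chosen to depend continuously on $x$ and $v$. We call it a \emph{push}.

The second tool is Hayashi's connecting lemma \cite{H2}. We use its uniform version, together with the description of the connecting orbit; see \cite{WX}, \cite{BC1} and \cite{C1}.

\begin{lemma}\label{l.connect}
For every $\eps>0$ there are $N\geq1$, $\rho>1$ and $\delta_0>0$ with the following property. Let $B=B(z,\delta)$, with $\delta<\delta_0$, be such that $B,f(B),\dots,f^N(B)$ are pairwise disjoint, and let $R$ be their union. Suppose that $x,y\notin R$ and that $f^i(x)$ and $f^{-j}(y)$ belong to $B(z,\delta/\rho)$ for some $i,j\geq1$. Then there is $g$, $\eps$-close to $f$ and equal to $f$ outside $R$, with an orbit segment from $x$ to $y$ contained in
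$$R\cup\{x,\dots,f^i(x)\}\cup\{f^{-j}(y),\dots,y\}.$$
\end{lemma}

The third tool is a special case of Gourmelon's version of the Franks lemma \cite{G2}, applied to the path of cocycles which multiplies the center derivative by $e^{2t\eps}$, $0\leq t\leq1$.

\begin{lemma}\label{l.franks}
Let $g$ be $O(\eps)$-close to $f$, let $q$ be a periodic point with $-\eps<\lambda^c(q)<0$, and let $y$ and $z$ be points of the strong stable and strong unstable manifolds of $\SO(q)$. There is a diffeomorphism $O(\eps)$-close to $g$, equal to $g$ on $\SO(q)$ and outside an arbitrarily small neighborhood of it, for which $\lambda^c(q)>0$ and the points $y$ and $z$ still belong to the respective strong manifolds.
\end{lemma}

The next criterion is a form of the strong homoclinic intersections used in \cite{BD} and \cite{CP}.

\begin{lemma}\label{l.cycle}
Let $g$ be $O(\eps)$-close to $f$ and let $p$ be a periodic point with $-\eps<\lambda^c(p)<0$. Let $x$ be a homoclinic point of $p$, a point of $\SO(p)$, or a periodic point homoclinically related to $p$. If $W^{ss}(x)\cap W^u(p)$ contains a point $y\neq x$, then some diffeomorphism $O(\eps)$-close to $f$ has a heterodimensional cycle.
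\end{lemma}

\begin{proof}
If $y$ is an iterate of $x$, then the leaf $W^{ss}(x)$ is periodic. It therefore contains a point of $\SO(p)$, and we replace $x$ by that point. So we may assume that $y$ is not on the orbit of $x$.

Let $Z$ be a chain transitive hyperbolic set which contains $p$ and $x$, is made of finitely many orbits, is not reduced to $\SO(p)$, and does not contain $y$. If $x$ is homoclinic we take the closure of its orbit. Otherwise we add to $\SO(p)\cup\SO(x)$ connecting orbits in both directions, of which there are infinitely many to choose from. By the shadowing lemma there are periodic points $q_k\to x$, not on $\SO(p)$, whose orbits approach $Z$ and spend a proportion of time tending to one near $\SO(p)$. Thus $\lambda^c(q_k)\to\lambda^c(p)$. There are also orbits in $W^u(q_k)\cap W^s(p)$ which approach $Z$.

The leaves $W^{ss}(q_k)$ contain points $y_k\to y$. Fix a closed ball around $y$ disjoint from $Z$ and from the rest of the orbit of $y$. For large $k$, the forward orbit of $y_k$ does not return to this ball. We precompose $g$ with a push, supported in the ball, sending $y$ to $y_k$. Now $W^u(p)$ meets the strong stable manifold of $\SO(q_k)$, and the strong unstable manifold of $\SO(q_k)$ still meets $W^s(p)$. Lemma \ref{l.franks} changes the stable dimension of $q_k$ and keeps both intersections.
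\end{proof}

We shall also use a standard fact. If $\Gamma$ is a homoclinic orbit of a hyperbolic periodic orbit $P$, there is $c>0$ such that
\begin{equation}\label{e.isolated}
d(x,\ov\Gamma\setminus\{x\})\geq c\,d(x,P)\quad\text{for all }x\in\Gamma.
\end{equation}
Indeed, the two ends of $\Gamma$ lie in transverse submanifolds, and along each end the distance to $P$, in a norm adapted to $P$, changes by a definite factor at every step.

\section{Closest Pairs}

Fix $L\geq1$, to be specified below. For distinct nearby points $a,b\in\Lambda$, with $v=b-a$, we put
$$s(a,b)=|v^s|,\qquad m(a,b)=|v^c|+|v^u|/L.$$
The pair is \emph{stable} if $m\leq s$. For a compact invariant set $X\subset\Lambda$, let $\psi(X)$ be the infimum of $s+m$ over the stable pairs in $X$.

\begin{lemma}\label{l.pairs}
Let $X\subset\Lambda$ be compact and invariant.
\begin{itemize}
\item[a)] If $X$ has a strong stable connection, it contains pairs with $m<s$ and $s$ arbitrarily small.
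\item[b)] Suppose that $X$ contains pairs $a_k\neq b_k$ with $d(a_k,b_k)\to0$ and $|(b_k-a_k)^s|\geq\theta|b_k-a_k|$, for some $\theta>0$. Then $X$ has a strong stable connection, one of whose points is a limit of iterates of the $a_k$.
\end{itemize}
In particular, $\psi(X)=0$ if and only if $X$ has a strong stable connection.
\end{lemma}

\begin{proof}
For a), iterate the connection forward. The difference of the two points tends to zero and becomes tangent to $E^s$.

For b), by \eqref{e.metric} there is $r>0$ such that, for pairs at distance less than $r$, the condition $|v^s|\geq\theta|v|$ is preserved by $f^{-1}$, and $|v^s|$ grows by a definite factor. Iterate $(a_k,b_k)$ backwards until the distance first exceeds $r/2A$, and take a limit. We obtain two distinct points whose forward iterates remain $r$-close and satisfy the same cone condition. If $r$ is small, such points lie on one strong stable leaf.
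\end{proof}

From now on $X=X_k\subset\Lambda$ is a sequence of compact invariant sets with $\psi(X_k)>0$ and $\psi(X_k)\to0$. We omit the index $k$. All constants are fixed before $k\to\infty$, the symbol $o(\cdot)$ refers to this limit, and statements hold for large $k$.

A \emph{closest pair} is a sequence of pairs $a,b\in X$ such that, with $D=s(a,b)$ and $m=m(a,b)$,
$$m\leq(1+o(1))D\quad\text{and}\quad D+m=(1+o(1))\psi(X).$$
It is \emph{non-recurrent} if $d(f^i(a),a)/D\to\infty$ for every $i\geq1$. Both notions are symmetric in $a$ and $b$.

\begin{lemma}\label{l.gap}
A closest pair satisfies $m\geq c_0D$, where $c_0=(1-\lambda)/4A^2$.
\end{lemma}

\begin{proof}
The image pair has $D/A\leq s\leq\lambda D+o(D)$, and its value of $m$ is at most $Am+o(D)$. If $m<c_0D$, the image pair is stable and its value of $s+m$ is less than $\frac{1+\lambda}{2}D<\psi(X)$, which is impossible.
\end{proof}

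Note that $c_0$ does not depend on $L$. Given $\eps$ and a number $0<\kappa\leq c_0/20$, we now fix
\begin{equation}\label{e.constants}
n\geq 3/\eps\kappa,\qquad L=A^{2n},\qquad T>n\ \text{ with }\ \lambda^TL\leq\kappa.
\end{equation}

Let $(a,b)$ be a non-recurrent closest pair. Put $a_j=f^{-j}(a)$, $b_j=f^{-j}(b)$ and $w_j=\|Df^{-j}|E^c(a)\|$. For $\zeta\in T_aM$ we write
$$[\zeta]_j=a_j+Df^{-j}(a)\zeta.$$
If $j$ is bounded and $|\zeta|=O(D)$, then $f([\zeta]_j)=[\zeta+o(D)]_{j-1}$. By \eqref{e.metric}, if $r=O(D)$, every point of the ball $B([\zeta]_j,w_jr)$ has the form $[\zeta+\xi+o(D)]_j$ with
\begin{equation}\label{e.ball}
|\xi^s|\leq r,\qquad|\xi^c|\leq r,\qquad|\xi^u|\leq A^{2j}r.
\end{equation}

Let $\sigma=(b-a)^s$ and $I=\{c\in E^c(a):|c|\leq m-10\kappa D\}$. The \emph{tube} is the set $\ST=\ST_1\cup\dots\cup\ST_n$, where
$$\ST_j=\bigcup_{c\in I}B([\sigma+c]_j,\,w_j\kappa D).$$
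Its pieces are pairwise disjoint, by non-recurrence.

\begin{lemma}\label{l.tube}
For $c\in I$ and $1\leq j\leq n$, the ball $B([\sigma+c]_j,2w_j\kappa D)$ does not meet $X$. In particular $X\cap\ST=\emptyset$.
\end{lemma}

\begin{proof}
If $z\in X$ belongs to this ball, then \eqref{e.ball} and the choice of $L$ give
$$|s(a,f^j(z))-D|\leq2\kappa D+o(D),\qquad m(a,f^j(z))\leq m-6\kappa D+o(D).$$
So $(a,f^j(z))$ is a stable pair whose value of $s+m$ is at most $D+m-3\kappa D<\psi(X)$.
\end{proof}

Let $\bar c$ be the point of $I$ nearest to $(b-a)^c$. We put
$$\hat e=[\sigma+\bar c]_T,\qquad e=f^{T-n}(\hat e)=[\sigma+\bar c+o(D)]_n,$$
and we call $e$ the \emph{entrance} of the tube. We have $|\bar c-(b-a)^c|\leq10\kappa D$, $|(b-a)^u|\leq Lm$ and $\|Df^{-T}|E^u(a)\|\leq\lambda^Tw_T$. Hence
\begin{equation}\label{e.entrance}
d(\hat e,b_T)\leq12\kappa\,w_TD.
\end{equation}

Next we move the orbit of $e$ inside the tube. Identify $E^c(a)$ isometrically with the real line. For $t\in[-1,1]$, the point $c_t=tc_0D/2$ belongs to $I$, by Lemma \ref{l.gap}. Put $c_{t,j}=\frac jn\bar c+(1-\frac jn)c_t$. Let $\varphi_t$ be the composition, over $1\leq j\leq n$, of the pushes supported in $B([\sigma+c_{t,j}]_j,w_j\kappa D)$ by the vectors $Df^{-j}(c_{t,j-1}-c_{t,j})$. These vectors have length at most $3w_jD/n\leq\eps w_j\kappa D$. So $\varphi_t$ is $O(\eps)$-close to the identity, it is supported in $\ST$, and
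\begin{equation}\label{e.sweep}
(f\circ\varphi_t)^n(e)=a+\sigma+c_t+o(D).
\end{equation}

\begin{proposition}\label{p.sweep}
Let $g$ be $O(\eps)$-close to $f$ and equal to $f$ on $\ST$, and put $g_t=g\circ\varphi_t$. Let $p$ be a periodic point of $g$ with $-\eps<\lambda^c(p)<0$ whose orbit avoids $\ST$. Assume that
\begin{itemize}
\item[i)] $e\in W^u(p)$ for $g$, and $g^{-i}(e)\notin\ST$ for all $i\geq1$;
\item[ii)] there is a continuous family of points $x_t$, with $d(x_t,a)\leq c_0D/10$, such that $x_t$ belongs to $\SO(p)$ or is a homoclinic point of $p$ for $g_t$.
\end{itemize}
Then some diffeomorphism $O(\eps)$-close to $f$ has a heterodimensional cycle.
\end{proposition}

\begin{proof}
By i), the local strong unstable manifold $\Delta_t$ of $g_t^n(e)$ is contained in $W^u(p)$ for $g_t$. In the chart at $a$, it is a graph over $E^u$ with slope $O(\eps)$ through the point \eqref{e.sweep}. Likewise $W^{ss}(x_t)$ is a graph over $E^s$ with slope $O(\eps)$. There is a unique pair of points, one on each graph, with the same stable and unstable coordinates, and it depends continuously on $t$. Their center coordinates differ by
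$$c_t-(x_t-a)^c+O(\eps)D.$$
For small $\eps$ this has opposite signs at $t=-1$ and $t=1$. So $\Delta_t$ meets $W^{ss}(x_t)$ for some $t$. The intersection point is not $x_t$, since its stable coordinate is close to $\sigma$. Lemma \ref{l.cycle} applies.
\end{proof}

\section{Homoclinic Classes}

We first recall what is known far from homoclinic bifurcations. The chain recurrence class of a periodic point $p$ of a generic diffeomorphism is its homoclinic class $H(p)$ \cite{BC1}. In the next statement, item a) follows from \cite{BC1} and \cite{ABCDW}, the last assertion of item c) is the main theorem of \cite{BGW}, and the rest is due to Crovisier \cite{C3} and to Crovisier and Pujals \cite{CP}.

\begin{theorem}\label{t.known}
Let $f$ be generic among the diffeomorphisms far from homoclinic bifurcations.
\begin{itemize}
\item[a)] The periodic points of $f$ are hyperbolic, and any two in the same class are homoclinically related.
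\item[b)] Each homoclinic class $H(p)$ has a dominated splitting $E^s\oplus E^c_1\oplus E^c_2\oplus E^u$. Here $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, each $E^c_i$ is either trivial or one-dimensional and weak, and the stable dimension of $p$ is $\dim(E^s\oplus E^c_1)$.

The bundle $E^s\oplus E^c_1$ is thin trapped. That is, there are continuous families of open $C^1$ discs $\SW_x$, $x\in H(p)$, of arbitrarily small diameter, with $\SW_x$ tangent to this bundle at $x$ and $f(\ov{\SW_x})\subset\SW_{f(x)}$.
\item[c)] Each aperiodic class is partially hyperbolic with one-dimensional center, and all its invariant measures have zero center exponent. It is accumulated by non-trivial homoclinic classes.
\item[d)] The bundles $E^s$ and $E^u$ are non-trivial, unless the class is a sink or a source.
\end{itemize}
\end{theorem}

The following proposition is a consequence of \cite{BC2}, \cite{PS1} and \cite{PS2}. We give the deduction in the appendix.

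\begin{proposition}\label{p.noconnection}
For a generic $f\in\diff^1(M)$, every chain transitive compact set which is partially hyperbolic with one-dimensional center and has no strong stable connection is hyperbolic.
\end{proposition}

Let $\SG$ be the set of diffeomorphisms $f$ far from homoclinic bifurcations such that these two statements hold for $f$ and for $f^{-1}$. The aim of this section is the following.

\begin{proposition}\label{p.homoclinic}
Let $f\in\SG$ and let $\Lambda$ be partially hyperbolic with one-dimensional center. There is $\eps>0$ such that no homoclinic class $H(p)\subset\Lambda$ with $-\eps<\lambda^c(p)<0$ has a strong stable connection.
\end{proposition}

Choose $\eps$ so small that no diffeomorphism $O(\eps)$-close to $f$ has a heterodimensional cycle. Let $N$ and $\rho$ be given by Lemma \ref{l.connect}, and let $H=H(p)$ be as in the statement. We begin by moving away from the periodic orbits.

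\begin{lemma}\label{l.nonrec}
For any $L$, if $(a,b)$ is a sequence of stable pairs in $H$ with $D=s(a,b)\to0$, then $d(f^i(a),a)/D\to\infty$ for every $i\geq1$. In particular $d(a,\SO(p))/D\to\infty$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $a$ tends to a point $q\in H$ with $f^i(q)=q$. As $q$ is hyperbolic, $d(a,q)=O(D)$, and so $d(b,q)=O(D)$. One of the vectors $a-q$ and $b-q$ has stable component at least $D/3$. By Lemma \ref{l.pairs}, after replacing $q$ by an iterate, there is $y\in H\cap W^{ss}(q)$ with $y\neq q$.

If $q\notin\SO(p)$, choose heteroclinic orbits from $p$ to $q$ and from $q$ to $p$ which do not contain $y$. Take a ball around $y$ so small that it and its first $N$ iterates are pairwise disjoint and miss these orbits, $\SO(p)$, $\SO(q)$ and the forward orbit of $f^{N+1}(y)$. Since $y$ is a limit of homoclinic points, Lemma \ref{l.connect} gives a perturbation for which $f^{N+1}(y)\in W^u(p)$. This point is still in $W^{ss}(f^{N+1}(q))$, so Lemma \ref{l.cycle} gives a cycle, contrary to the choice of $\eps$.
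\end{proof}

\begin{proof}[Proof of Proposition \ref{p.homoclinic}]
Suppose that $H$ has a strong stable connection. Fix $\kappa$ so that $\rho\kappa$ is much smaller than $c_0$, and then $n$, $L$ and $T>n+N$ as in \eqref{e.constants}.

Let $\Gamma=\Gamma_k$ be a homoclinic orbit of $p$ which is $1/k$-dense in $H$, and let $X=\ov\Gamma$. By Lemma \ref{l.pairs}, $\psi(X)\to0$. For each $k$ we have $\psi(X)>0$. Indeed, by \eqref{e.isolated}, stable pairs in a fixed $X$ with $D\to0$ would satisfy $d(a,\SO(p))=O(D)$, against Lemma \ref{l.nonrec}. So we can choose a closest pair $(a,b)$ made of stable pairs. By the same lemma it is non-recurrent and lies in $\Gamma$. We shall check the two hypotheses of Proposition \ref{p.sweep}.

\emph{The first visit.} Put $\delta=13\rho\kappa w_TD$. Consider the first point $z$ of the orbit $\Gamma$ which belongs to $B(a_T,\delta)\cup B(b_T,\delta)$. It exists because these balls are at a positive distance from $\SO(p)$. Exchanging $a$ and $b$ changes $D$ and $w_T$ only by factors $1+o(1)$. So we may assume that
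$$z\in B(a_T,\delta),$$
and we construct the tube $\ST$ with this labelling.

Let $R$ be the union of $B(b_T,\delta)$ and its first $N$ iterates. By non-recurrence these sets are pairwise disjoint and disjoint from $\ST$. By \eqref{e.ball}, every point of $R\cup\ST$ has the form
\begin{equation}\label{e.side}
[\zeta]_j\quad\text{with}\quad1\leq j\leq T,\quad|\zeta|=O(D),\quad|\zeta^s|\geq D/2.
\end{equation}
The point $z$ and its backward orbit avoid $R$, because $z$ is the first visit. They avoid $\ST$ by Lemma \ref{l.tube}.

\emph{Reaching the entrance.} By \eqref{e.entrance}, both $b_T$ and $\hat e$ belong to $B(b_T,\delta/\rho)$. We apply Lemma \ref{l.connect} to a point far in the past of $\Gamma$ and to $e$. We get $g$, equal to $f$ outside $R$, for which $e\in W^u(p)$. The points $g^{-i}(e)$, $i\geq1$, belong to $\Gamma$, to $R$, or to $\{f^l(\hat e):0\leq l<T-n\}$. None of these sets meets $\ST$, so hypothesis i) holds. Moreover $z\in W^u(p)$ for every $g_t=g\circ\varphi_t$.

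\emph{The homoclinic point.} Since $p$ is hyperbolic, there are a neighborhood $V$ of $\SO(p)$ and $\beta>0$ such that every sequence $(y_i)_{i\geq0}$ in $V$ with $d(y_{i+1},f(y_i))\leq\beta\,d(y_i,\SO(p))$ converges to $\SO(p)$. The maps $g_t$ and $f$ are $O(D)$-close in the $C^0$ distance, and they differ only on $R\cup\ST$, whose distance to $\SO(p)$ is much larger than $D$. Hence every $g_t$-orbit which ends up in $V$ belongs to $W^s(p)$.

Fix trapped discs $\SW_x$, independent of $k$, with diameter much smaller than the size of $V$. We define points $y_i\in\SW_{f^i(a)}\cap W^u(p)$ for $i\geq-T$, which depend continuously on $t$. The point $y_{-T}$ is the intersection of $\SW_{a_T}$ with the local strong unstable manifold of $z$ for $g_t$. The point $y_{i+1}$ is the intersection of $\SW_{f^{i+1}(a)}$ with the local strong unstable manifold of $g_t(y_i)$. It exists because $g_t(y_i)$ is $O(D)$-close to $f(y_i)$, which lies in this disc at a definite distance from its boundary. The correction $d(g_t(y_i),y_{i+1})$ is $O(D)$, and it vanishes if $y_i\notin R\cup\ST$.

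By transversality, $d(y_{-T},a_T)\leq2\delta$. The vector $y_{-T}-a_T$ lies in $E^s\oplus E^c$ up to $o(D)$. So \eqref{e.ball} gives $y_{-T}=[\zeta]_T$ with
$$|\zeta|\leq60\rho\kappa D\leq c_0D/20.$$
By \eqref{e.side} and non-recurrence, any bounded number of iterates of this point avoid $R\cup\ST$. Therefore $y_0=a+\zeta+o(D)$, and the corrections vanish up to a time which tends to infinity with $k$.

The corrections are made along strong unstable leaves, which $g_t^{-1}$ contracts uniformly. It follows that
$$x_t=\lim_{i\to\infty}g_t^{-i}(y_i)$$
exists, is continuous in $t$, belongs to $W^u(p)$, and satisfies $d(x_t,y_0)=o(D)$. Its forward orbit stays within $O(D)$ of the discs $\SW_{f^i(a)}$. Since $f^i(a)$ tends to $\SO(p)$, this orbit ends up in $V$. So $x_t$ is a homoclinic point of $p$ with $d(x_t,a)\leq c_0D/10$, and hypothesis ii) holds.

Proposition \ref{p.sweep} now gives a heterodimensional cycle, a contradiction.
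\end{proof}

\section{Aperiodic Classes}

\begin{proposition}\label{p.aperiodic}
A diffeomorphism $f\in\SG$ has no aperiodic class.
\end{proposition}

The proof takes the whole section. Suppose that $K$ is an aperiodic class, and let $\Lambda$ be the maximal invariant set in a small closed neighborhood of $K$. It is partially hyperbolic with one-dimensional center.

By Theorem \ref{t.known} there are non-trivial homoclinic classes $H_k\subset\Lambda$ which converge, in the Hausdorff topology, to a chain transitive set $K'\subset K$. The center exponents of their periodic points tend to zero. Passing to a subsequence, and replacing $f$ by $f^{-1}$ if necessary, we assume that these exponents are negative. For large $k$, the class $H_k$ has no strong stable connection, by Proposition \ref{p.homoclinic}, and so it is a hyperbolic basic set, by Proposition \ref{p.noconnection}. The set $K'$ is not hyperbolic, so it does have a strong stable connection. By Lemma \ref{l.pairs}, for every $L$,
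$$\psi(H_k)>0\quad\text{and}\quad\psi(H_k)\to0.$$
Closest pairs of $H_k$ are non-recurrent, because $K$ has no periodic point.

\subsection*{The constants}
Since all center exponents on $K$ vanish, for every $\eta>0$ the function $\log\|Df|E^c\|$ is cohomologous on $K$, through a continuous function, to one of modulus less than $\eta$. So, after a conformal change of the metric and a reduction of $\Lambda$,
$$e^{-\eta}\leq\|Df|E^c\|\leq e^{\eta}\quad\text{on }\Lambda.$$
For small $\eta$, the new metric satisfies \eqref{e.metric} with the constants $\sqrt\lambda$ and $A^3$, which we rename $\lambda$ and $A$. They do not depend on $\eta$.

We may therefore choose the constants in this order. First we take $\eps$ so that no diffeomorphism $O(\eps)$-close to $f$ has a heterodimensional cycle. Next we take $\kappa=c_0/300$, the numbers $n$, $L$, $T$ of \eqref{e.constants}, and $\theta=\eps A^{-T}/30$. Finally we take $\eta$ small compared with all of them. We write $H=H_k$, and $D$ refers to a closest pair of $H$.

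\begin{lemma}\label{l.flat}
If $x,x'\in H$ and $v=x'-x$ satisfies $|v|\leq D/8A$, then $|v^s|\leq\theta|v|$.
\end{lemma}

\begin{proof}
Suppose not, and let $v_j=f^{-j}(x')-f^{-j}(x)$. By domination there is a first $j\geq0$, bounded in terms of $\theta$ and $\lambda$, with $|v_j^s|\geq2(|v_j^c|+|v_j^u|)$. Up to that time $|v_i^c|+|v_i^u|\leq2|v|$, because $\eta$ is small. Hence $|v^s_j|\leq5A|v|$. We have found a stable pair with $s+m\leq7A|v|\leq7D/8<\psi(H)$.
\end{proof}

\subsection*{A periodic orbit approached from both sides}
In the local stable manifold of a point of $H$, the strong stable leaves have codimension one. Take a periodic point of $H$. The forward iterates of one of its homoclinic points lie on pairwise distinct strong stable leaves. So its local stable manifold contains three points $y^-,y^0,y^+\in H$ such that the leaf of $y^0$ separates $y^-$ from $y^+$.

Let $p\in H$ be a periodic point close to $y^0$. The local unstable manifolds of $y^-$ and $y^+$ cut the local stable manifold of $p$ at points of $H$, on opposite sides of $W^{ss}(p)$. Hence $p$ has homoclinic orbits $\Gamma^-,\Gamma^+\subset H$ which approach it from opposite sides. Their forward ends, which we call \emph{tails}, are tangent to $E^c$.

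The orbit $P=\SO(p)$ can be chosen as dense in $H$ and as long as we wish. So we may assume that $P$ contains a closest pair $(a,b)$ of $H$, and that its center multiplier has modulus less than $1/3$. We construct the tube $\ST$ of this pair, and we put
$$Y=P\cup\Gamma^-\cup\Gamma^+\subset H.$$

Our perturbation will not touch $P$, so hypothesis ii) of Proposition \ref{p.sweep} will hold with $x_t=a$. It remains to bring $W^u(p)$ to the entrance.

\subsection*{A backward pseudo-orbit}
We start from $z_0=\hat e$. Given $z_i$, let $x_i$ be a point of $Y$ nearest to it, let $r_i=d(z_i,x_i)$ and $v_i=z_i-x_i$, and define
\begin{equation}\label{e.rule}
z_{i+1}=f^{-1}(x_i)+(1-\eps)Df^{-1}(v_i^c+v_i^u).
\end{equation}

\begin{lemma}\label{l.descent}
We have $A^{-T}\kappa D\leq r_0\leq13\kappa D$ and, for every $i\geq0$,
$$|v_i^s|\leq\eps r_i,\qquad d(z_{i+1},f^{-1}(z_i))\leq3A\eps r_i,\qquad\frac{r_i}{2A}\leq r_{i+1}\leq\Big(1-\frac\eps2\Big)r_i.$$
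\end{lemma}

\begin{proof}
The numbers $w_j$, $j\leq T$, are close to one. So the bounds on $r_0$ follow from \eqref{e.entrance} and from Lemma \ref{l.tube} applied near $e=f^{T-n}(z_0)$. The point $x_0$ is within $26\kappa D$ of $b_T$, and $(z_0-b_T)^s=o(D)$. By Lemma \ref{l.flat}, $|v_0^s|\leq26\theta\kappa D+o(D)\leq\eps r_0$.

Assume that $|v_i^s|\leq\eps r_i$. Then \eqref{e.rule} gives the second inequality, and also
$$r_{i+1}\leq d(z_{i+1},f^{-1}(x_i))\leq(1-\eps)e^\eta(1+o(1))r_i\leq(1-\eps/2)r_i.$$
Since $Y$ is invariant, $r_{i+1}\geq r_i/A-3A\eps r_i\geq r_i/2A$. Finally, $x_{i+1}$ is within $2r_i$ of $f^{-1}(x_i)$. So Lemma \ref{l.flat} gives $|v_{i+1}^s|\leq(2\theta+o(1))r_i\leq\eps r_{i+1}$.
\end{proof}

For $x\in Y\setminus P$, let $\iota(x)$ be the distance from $x$ to $P\cup\{f^{-l}(x):l\geq1\}$. The next lemma gives a time at which the pseudo-orbit can be joined to $W^u(p)$.

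\begin{lemma}\label{l.landing}
There is $C_1\geq1$, depending only on $\lambda$ and $A$, such that one of the following holds for some $i\geq1$:
\begin{itemize}
\item[a)] $|v_i^c|\leq\eps r_i$;
\item[b)] $x_i\notin P$ and $r_i\leq C_1\eps\,\iota(x_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $k$ is fixed and $o(\cdot)$ refers to $i\to\infty$. Suppose that both conditions always fail. By \eqref{e.isolated} and the failure of b), $d(x_i,P)=O(r_i)$. So $d(z_i,P)$ is comparable to $r_i$ and tends to zero. For large $i$, the points $p_i\in P$ nearest to $z_i$ satisfy $p_{i+1}=f^{-1}(p_i)$. Put $\zeta_i=z_i-p_i$ and $\xi_i=x_i-p_i$.

Either $x_i$ is in the local unstable manifold of $P$ and $\xi_i=\xi_i^u+o(r_i)$, or it is in a tail and $\xi_i=\xi_i^c+o(r_i)$. Also $z_i$ is at least as close to $x_i$ as to $p_i$. In both cases it follows that $\xi_i^c$ lies between $0$ and $2\zeta_i^c$, up to $o(r_i)$. By the failure of a),
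$$|\zeta_i^c|\geq|\zeta_i^c-\xi_i^c|-o(r_i)\geq\eps r_i/2,$$
so the errors $o(r_i)$ are negligible compared with $|\zeta_i^c|$. By \eqref{e.rule}, $\zeta_{i+1}^s=o(r_i)$ and
$$\zeta^{*}_{i+1}=Df^{-1}\big((1-\eps)\zeta_i^{*}+\eps\xi_i^{*}\big)+o(r_i)\qquad\text{for }*=c,u.$$
Thus $\zeta_{i+1}^c=(1+O(\eps))Df^{-1}\zeta_i^c$ and $|\zeta_{i+1}^u|\leq\lambda|\zeta_i^u|+3\eps|\zeta_i|$. Consequently, for all large $i$,
$$|\zeta_i-\zeta_i^c|=O(\eps)|\zeta_i^c|.$$

Fix a large $i_0$. Since the tails approach $P$ from both sides, there is a point $y$ of a tail, near $p_{i_0}$, whose center coordinate has the sign of $\zeta^c_{i_0}$ and smaller modulus. Compare $z_i$ with $f^{-(i-i_0)}(y)$. The latter eventually leaves a fixed neighborhood of $P$, while $\zeta_i\to0$. Their center coordinates keep a common sign and change modulus by factors $1+O(\eps)$ at each step. At the first time $i$ when the tail overtakes $z_i$, the two points are therefore within $O(\eps)|\zeta_i^c|$ of each other.

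For this $i$ we have $r_i=O(\eps)|\zeta_i^c|$, and so $x_i$ belongs to a tail. The earlier points of its orbit which are near $p_i$ either lie in the local unstable manifold of $P$, or lie in the tail and are more than twice as far from $p_i$. Hence $\iota(x_i)\geq|\zeta_i^c|/2$. So b) holds if $C_1$ is large enough, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.aperiodic}]
Take $i$ as in Lemma \ref{l.landing}. For $1\leq l<i$, let $B_l=B(z_l,r_l/2)$, and consider the push supported in $B_l$ which sends $z_l$ to $f^{-1}(z_{l-1})$. It exists by Lemma \ref{l.descent}. We also choose a point $y\in W^u(p)$ and a last ball $B_i$.
\begin{itemize}
\item In case a), let $y$ be the point of the local unstable manifold of $x_i$ with the same unstable coordinate as $z_i$. Then $d(y,z_i)\leq3\eps r_i$. We take $B_i=B(z_i,r_i/2)$.
\item In case b), let $y=x_i$ and $B_i=B(x_i,r_i/2C_1\eps)$.
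\end{itemize}
In both cases there is a push supported in $B_i$ which sends $y$ to $f^{-1}(z_{i-1})$.

We check that these perturbations do not interfere. Assign the time $-j$ to $\ST_j$, the time $l-T$ to $f^l(z_0)$ for $0\leq l<T-n$, the time $-T-l$ to $B_l$, and the time $-T-i-l$ to $f^{-l}(y)$ for $l\geq1$. Two of these objects whose times differ by a bounded non-zero amount lie within $o(1)$ of distinct iterates of a point of $K$. They are disjoint for large $k$, since $K$ has no periodic point.

For large time differences we compare distances to $Y$. The tube and the points $f^l(z_0)$ are at distance at least $A^{-T}\kappa D$ from $Y$. For $l<i$, the points of $B_l$ are at distance between $r_l/2$ and $3r_l/2$, and those of $B_i$ are at distance at most $r_i/\eps$. Since $r_l$ decreases geometrically, this separates any two of these sets whose times differ by more than a constant. In case a), the ball $B_i$ is at distance at least $r_i/2$ from $Y$, while $d(f^{-l}(y),Y)\leq2\lambda^{l/2}r_i$. In case b), the backward orbit of $y$ lies in $Y$, and it misses $B_i$ by the definition of $\iota$. So in both cases the points $f^{-l}(y)$ avoid all the balls and the tube. The orbit $P$ avoids them as well.

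Let $g$ be $f$ precomposed with all these pushes. It is $O(\eps)$-close to $f$, it equals $f$ on $\ST$ and near $P$, and $g^{i+T-n}(y)=e$. Thus $e\in W^u(p)$ for $g$, and the backward orbit of $e$ avoids $\ST$. Also $-\eps<-\eta\leq\lambda^c(p)<0$. Proposition \ref{p.sweep}, with $x_t=a$, gives a heterodimensional cycle $O(\eps)$-close to $f$. This contradiction ends the proof.
\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{t.general}]
Let $f\in\SG$. By Proposition \ref{p.aperiodic} it has no aperiodic class. Consider a homoclinic class $H$, with the splitting given by Theorem \ref{t.known}, and suppose that exactly one of the bundles $E^c_i$ is non-trivial. Replacing $f$ by $f^{-1}$ if necessary, we assume that it is $E^c_1$.

Then $H$ is partially hyperbolic with one-dimensional center, and it is the homoclinic class of periodic points whose center exponents are negative and arbitrarily close to zero. By Proposition \ref{p.homoclinic}, with $\Lambda=H$, it has no strong stable connection. By Proposition \ref{p.noconnection} it is hyperbolic, which is incompatible with $E^c_1$ being weak.

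So either both center bundles are trivial and $H$ is hyperbolic, or both are weak. In the second case $E^s$ and $E^u$ are non-trivial, by item d) of Theorem \ref{t.known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
A diffeomorphism which is not a limit of diffeomorphisms with a homoclinic tangency or a heterodimensional cycle is a limit of elements of $\SG$. When $d=3$ there is no room for four non-trivial bundles. So all the chain recurrence classes of an element of $\SG$ are hyperbolic. A hyperbolic class is isolated in the chain recurrent set. By compactness there are finitely many classes, and the diffeomorphism is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.ph}]
The hypothesis is open. It excludes homoclinic tangencies, because an orbit of tangency is chain recurrent and is incompatible with the domination. It also excludes classes with two weak bundles, since only one Lyapunov exponent, in a fixed position, can approach zero. We conclude as in the previous proof.
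\end{proof}

\begin{remark}
In the proof of Proposition \ref{p.homoclinic}, the future of $x_t$ may return to the support of the perturbation. The uniform expansion of $E^u$ is what makes these returns negligible. Over a class with two weak bundles, $E^u$ would have to be replaced by $E^c_2\oplus E^u$, and we lose the estimate $d(x_t,y_0)=o(D)$. This is where the method stops in dimension $d\geq4$.
\end{remark}

\section{Appendix}

Here we prove Proposition \ref{p.noconnection}, following the reduction used in \cite{CP} and \cite{BC2}. We need two results. The first is due to Bonatti and Crovisier \cite{BC2}.

\begin{theorem}\label{t.center}
Let $K$ be a partially hyperbolic set without strong stable connection. Then $K$ lies in the interior of a $C^1$ submanifold $S$ which is tangent to $E^c\oplus E^u$ along $K$ and is locally invariant, that is, $S\cap f(S)$ is a neighborhood of $K$ in $S$.
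\end{theorem}

The second is due to Pujals and Sambarino, in \cite{PS1} for surfaces and in \cite{PS2} in general. It is a local statement, and Theorem \ref{t.main} only needs the case of surfaces.

\begin{theorem}\label{t.ps}
Let $Z$ be a transitive compact set of a $C^2$ diffeomorphism, with a dominated splitting $E\oplus F$ such that $\dim E=1$ and $F$ is uniformly expanded. Assume that the periodic points near $Z$ are hyperbolic. Then $Z$ is hyperbolic, or it is a periodic cycle of normally hyperbolic circles whose return map is conjugate to an irrational rotation.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p.noconnection}]
Fix a countable basis of open sets of $M$, closed under finite unions. For $V$ in this basis, let $\Lambda_g(V)$ be the maximal invariant set of $g$ in $\ov V$, and let $R_g(V)$ be the chain recurrent set of $g|\Lambda_g(V)$. The set $R_g(V)$ is upper semicontinuous in $g$. So the diffeomorphisms for which it is hyperbolic form an open set $\mathcal U_V$. A generic $f$ lies in the boundary of none of these open sets. Given $K$ as in the statement, it is therefore enough to find $V\supset K$ such that $f\in\ov{\mathcal U_V}$, since $K\subset R_f(V)$.

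Let $S$ be given by Theorem \ref{t.center}, and let $V$ be a small neighborhood of $K$. Conjugating $f$ by a diffeomorphism $C^1$-close to the identity, we replace $S$ by a nearby smooth submanifold $S'$. We approximate the resulting map by a smooth one. It sends $S'$ to a submanifold which is $C^1$-close to $S'$ near $K$, so a further small correction makes $S'$ locally invariant again. We obtain smooth diffeomorphisms $g$ arbitrarily $C^1$-close to $f$. Inside $\ov V$ the distance to $S'$ is uniformly contracted by $g$, and hence $\Lambda_g(V)\subset S'$.

After a $C^2$-small perturbation preserving $S'$, the periodic points of $g|S'$ near $\Lambda_g(V)$ are hyperbolic. We may also assume that $\Lambda_g(V)$ contains no normally hyperbolic circle with irrational rotation number. Indeed, such a circle persists, and it carries a hyperbolic periodic orbit for an open and dense set of nearby maps, so the Baire argument applies.

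By Theorem \ref{t.ps}, applied in $S'$ to supports of measures, every ergodic measure on $\Lambda_g(V)$ has non-zero center exponent. If this exponent is positive, then all the exponents along $S'$ are positive, and the measure sits on a periodic source of $g|S'$. Such a source is isolated in $R_g(V)$. Removing the sources from $R_g(V)$ leaves a compact invariant set on which all measures have negative center exponent, and so this set is hyperbolic. The sources cannot accumulate on it, since a limit of their measures would have non-negative center exponent. Hence they are finite in number, and $g\in\mathcal U_V$.
\end{proof}

\end{document}
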